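\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\gv}{\mathbf{g}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{Sharp Growth Rates in Sandpiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Add $n$ particles at the origin of $\Z^d$ to a constant background of height $h$, where $d\le h\le 2d-2$, and stabilize. Fey, Levine and Peres showed that the set of toppled sites has radius of order $n^{1/d}$. In the plane we find the exact constant: the toppled square has area $(\lambda+o(1))n$, where $\lambda=2.26329\ldots$ is the real root of $\lambda^3-4\lambda^2+11\lambda-16$. The proof constructs the entire scaling limit of this sandpile.

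In every dimension we determine the radius up to an absolute constant factor, which tends to $1$ as $2d-1-h$ grows. For $h=2d-2$ this improves the previous bound by a factor of order $d$.
\end{abstract}

\maketitle

\section{Introduction}

In the abelian sandpile on $\Z^d$, a site holding $2d$ or more particles may \emph{topple}, passing one particle to each neighbor. Start with $h\le 2d-2$ particles at every site and $n$ more at the origin $o$, and topple until no site can. The outcome does not depend on the order of the topplings. Let $T_n$ be the set of sites that topple, and let
\[ r_n=\max\{|x_i| \,:\, x\in T_n,\ 1\le i\le d\} \]
be the radius of the smallest centered cube containing it. Throughout, $\omega_d$ is the volume of the unit ball of $\R^d$, and
\[ k=2d-1-h \]
is the \emph{capacity} of the background, the number of additional particles that a site can hold.

For $h<d$, Levine and Peres \cite{LP} placed $T_n$ between two balls with radii of order $n^{1/d}$. The high backgrounds $d\le h\le 2d-2$ are the subject of the main theorem of Fey, Levine and Peres \cite[Theorem~1.1]{FLP}:
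\begin{equation}\label{flp}
r_n\le \frac{d+o(1)}{k}\left(\frac{n}{\omega_d}\right)^{1/d}.
\end{equation}
In the plane the only such background is $h=2$, and then $T_n$ is a square \cite{FR}. Its radius is at least about $0.56\sqrt n$ by \cite{LP} and at most about $1.13\sqrt n$ by \eqref{flp}. Simulations by Wilson, reported in \cite{FLP}, suggest $0.75\sqrt n$.

Much has since been learned about the structure of sandpiles. The rescaled odometer has a limit \cite{PS,Bou}. In the plane this limit solves an equation governed by an Apollonian circle packing \cite{LPS16,LPS17}, and every limit of the rescaled sets $T_n$ has flat sides \cite{Kal}. To our knowledge, however, the constant in \eqref{flp} has not been improved, and the limit has not been identified for any constant background on $\Z^2$.

Our main result, proved in section~\ref{sec:plane}, gives the exact growth rate in the plane.

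\begin{theorem}\label{thm:plane}
Let $d=h=2$, and let $\lambda$ be the real root of
\[ \lambda^3-4\lambda^2+11\lambda-16=0 . \]
Then
\[ \lim_{n\to\infty}\frac{r_n}{\sqrt n}=\frac{\sqrt\lambda}{2}=0.75221\ldots \]
\end{theorem}

The proof describes the whole pattern. Up to a null set, the limiting square is partitioned into patches, two for each circle of the Apollonian band packing. On each patch the limiting odometer is quadratic, and the limiting density of particles is $2$ plus the diameter of the circle.

Piecewise quadratic structure in sandpiles was observed by Ostojic \cite{Ost}. Dhar, Sadhu and Chandra \cite{DSC} computed a pattern on a directed lattice, taking the adjacency of its patches from simulation, by solving a linear problem on a two-sheeted square grid. We borrow that idea. On $\Z^2$ the patches also fill infinitely many gaps between the cells of such a grid. Levine, Pegden and Smart \cite{LPS16} showed how to fill a gap with three sides. The new ingredients here are a rule for filling a gap with four sides, which is the source of the cubic equation; an explicit solution of the resulting linear system; and a winding number argument showing that the patches do not overlap. A description of a related object, the identity of the sandpile group of a square, was announced by Sportiello in 2015; see \cite[\S1.1]{Kai}.

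In higher dimensions, the gap between \eqref{flp} and the inner bound of \cite{LP} is a factor of about $d/k$. Our second result, proved in section~\ref{sec:high}, reduces it to an absolute constant.

\begin{theorem}\label{thm:high}
Let $d\le h\le 2d-2$, and put $R_n=\big(n/((d+k)\omega_d)\big)^{1/d}$. Then
\[ \sqrt{1+\frac1k}\ \le\ \liminf_{n\to\infty}\frac{r_n}{R_n}\ \le\ \limsup_{n\to\infty}\frac{r_n}{R_n}\ \le\ 1+\frac{12}{k}. \]
\end{theorem}

Thus $r_n/R_n$ exceeds $1$ by an amount of order $1/k$, uniformly over the whole range of $d$ and $h$. For $h=2d-2$ the radius has order $d^{1/2}n^{1/d}$, whereas \eqref{flp} gives $d^{3/2}n^{1/d}$. The outer bound is smaller than \eqref{flp} whenever $h\ge d+11$; for smaller $h$, the factor $d/k$ is already at most $1+12/k$. We do not find the exact constant when $d\ge3$.

\section{Least Action Principle}

Write $\Delta v(x)=\sum_{y\sim x}(v(y)-v(x))$ for functions on $\Z^d$; for functions on the continuum, $\Delta$ is the usual Laplacian. For $d\ge2$ and any integer $k\ge1$, the \emph{odometer} $u_n^{d,k}(x)$ counts the topplings at $x$ when $n$ particles are added to the background of capacity $k$. The background height may be negative. The least action principle \cite[Lemma~2.3]{FLP} states that $u_n^{d,k}$ is the pointwise smallest function $v:\Z^d\to\N=\{0,1,\ldots\}$ satisfying
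\[ \Delta v+n\delta_o\le k . \]
It has the following local form.
\begin{itemize}
\item[(L)] Let $D\subset\Z^d\setminus\{o\}$. If $v$ is $\N$-valued on $D$ and its outer boundary, $\Delta v\le k$ on $D$, and $v\ge u_n^{d,k}$ on the outer boundary, then $v\ge u_n^{d,k}$ on $D$.
\end{itemize}
To see this, replace $u_n^{d,k}$ on $D$ by its minimum with $v$. Taking instead the minimum with a mirror image, beyond a hyperplane $x_i=t+\frac12$, gives the familiar fact that $u_n^{d,k}$ is nonincreasing in each $|x_i|$.

We use two earlier theorems in addition to \eqref{flp}.

\begin{theorem}[{\cite[Theorem~4.1]{LP}, \cite[Theorem~3.1]{FLP}}]\label{thm:LP}
Fix $d$ and $k$. The function $u_n^{d,k}$ is positive on the centered ball of radius $(n/(k\omega_d))^{1/d}-O(1)$. If $k\ge d$, it vanishes outside the centered ball of radius $(1+o(1))\big(n/((k-d+1)\omega_d)\big)^{1/d}$.
\end{theorem}

The cited inner bound concerns sites that topple or receive a particle. By the monotonicity just noted, it holds for toppled sites at the cost of $O(1)$ in the radius.

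For the second theorem, identify $\R^2$ with $\C$. The \emph{band packing} starts from the lines $\re\zeta\in\Z$ and the \emph{large circles}, which have radius $\frac12$ and centers in $\frac12+\Z[i]$. A circle is then inscribed in every curvilinear triangle that remains, repeatedly. Below, $C$ denotes a circle of this packing, never a line. If $C$ has center $w$ and radius $\rho$, let $A_C$ be the Hessian of
\[ z\mapsto \tfrac12\re(wz^2)+\tfrac12\rho|z|^2 . \]
Its eigenvalues are $\rho\pm|w|$. Let $\Gamma$ be the set of symmetric $2\times2$ matrices $A$ for which some $v:\Z^2\to\Z$ satisfies $\Delta v\le1$ and $v(x)\ge\frac12x^TAx$ everywhere.

\begin{theorem}[{\cite{LPS17}; see \cite[Theorem~1.2]{LPS16}}]\label{thm:LPS}
The sets $\Gamma$ and $\{A: A\le A_C\text{ for some }C\}$ have the same closure.
\end{theorem}

The packing in those papers is twice the size of ours, and \cite{LPS16} uses $\Delta v\le3$, which amounts to adding $x_1^2$ to $v$. For matrices of the above form, the matrix order is inclusion of the corresponding disks. The disks of the packing do not overlap, so for all $C$ and all $\epsilon>0$
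\begin{equation}\label{boundary}
A_C-\epsilon I\in\Gamma,\qquad A_C+\epsilon I\notin\Gamma .
\end{equation}

The next proposition reduces Theorem~\ref{thm:plane} to the construction of a single function. Steps 1--3 of the proof follow Pegden and Smart \cite{PS}. We write $u_n=u_n^{2,1}$ and $f_n=\Delta u_n+n\delta_o$, so that $2+f_n$ is the final configuration.

\begin{prop}\label{prop:identify}
Let $Q=[-r,r]^2$. Suppose that $u$ vanishes outside $Q$, that $u+\frac1{2\pi}\log|z|\in W^{2,q}_{\rm loc}(\C)$ for all $q<\infty$, and that at almost every point of $Q$ the Hessian $D^2u$ is one of the matrices $A_C$. Then $r_n/\sqrt n\to r$. Moreover $n^{-1}u_n(\lfloor\sqrt n z\rfloor)\to u(z)$ locally uniformly on $\C\setminus\{0\}$, and $f_n(\lfloor\sqrt n z\rfloor)\to\Delta u+\delta_0$ weakly-$*$ in $L^\infty$.
\end{prop}

\begin{proof}
\emph{Step 1: compactness.} We have $-2\le f_n\le1$ and $\sum f_n=n$, and by \eqref{flp} the support of $f_n$ has radius $O(\sqrt n)$. Pass to a subsequence along which the rescaled $f_n$ converge weakly-$*$ to some $f$. The function $u_n$ is the convolution of $f_n-n\delta_o$ with the potential kernel $\frac1{2\pi}\log|x|+\mathrm{const}+o(1)$. Hence the rescaled $u_n$ converge, locally uniformly away from $0$, to $U=\frac1{2\pi}\log|\cdot|*(f-\delta_0)$. This function is nonnegative and compactly supported, and $U+\frac1{2\pi}\log|z|\in W^{2,q}_{\rm loc}$. In particular $U$ has a second order Taylor expansion at almost every point. Let $z_0\ne0$ be such a point, and let $x_n$ and $b_n$ be lattice points nearest to $\sqrt nz_0$ and $\sqrt n\,\nabla U(z_0)$.

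\emph{Step 2: if $D^2U(z_0)\ge A+2\epsilon I$, then $A\in\Gamma$.} Put $a(x)=\frac12x^TAx$ and $v(x)=u_n(x_n+x)-u_n(x_n)-b_n\cdot x$. For a small fixed $\eta>0$ and $L=\eta\sqrt n$,
\[ v(x)\ge a(x)+\tfrac\epsilon2|x|^2-o(n)\qquad(|x|\le L). \]
For each $y\in\Z^2$ choose an integer-valued affine function $\ell_y$ that is within $1+|x-y|$ of $a(y)+Ay\cdot(x-y)$ at every $x$. Let
\[ V(x)=\min_{y:\,|x-y|\le L}\big(v(x-y)+\ell_y(x)\big). \]
The term indexed by $y$ is at least $a(x)+\frac\epsilon2|x-y|^2-o(n)$, and the term $y=x$ is at most $a(x)+1$. So for large $n$ the minimum is attained with $|x-y|\le L/2$, and for this $y$ we get $\Delta V(x)\le\Delta v(x-y)\le1$. Since $V-a$ is bounded below, $A\in\Gamma$.

\emph{Step 3: if $U(z_0)>0$, then $D^2U(z_0)+2\epsilon I\notin\Gamma$.} Otherwise let $v$ be a function witnessing membership in $\Gamma$, and consider
\[ v(x-x_n)-v(0)+b_n\cdot(x-x_n)+u_n(x_n)-1 . \]
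For small $\eta$ and large $n$, this is positive on the ball of radius $\eta\sqrt n$ about $x_n$ and exceeds $u_n$ on the boundary of that ball. It is less than $u_n$ at $x_n$, contradicting (L).

\emph{Step 4: $U=u$.} We use the Alexandrov--Bakelman--Pucci principle \cite[\S9.1]{GT} in the following form. If $\{\phi>0\}$ is nonempty and bounded, and $\phi$ is in $W^{2,q}$ near its closure for some $q>2$, then $D^2\phi$ is negative definite on a subset of $\{\phi>0\}$ of positive measure.

No circle of the packing surrounds $0$, so no $A_C$ is positive definite. Taking $\phi=-u$ shows that $u\ge0$. The difference $u-U$ has compact support and lies in $W^{2,q}$, even across the origin. If it is positive somewhere, there is a set of positive measure on which $u>0$ and $D^2U>D^2u=A_C$. This contradicts Step 2 and \eqref{boundary}. If it is negative somewhere, there is a set of positive measure on which $U>0$ and $D^2U<D^2u$, where $D^2u$ is $0$ or some $A_C$. This contradicts Step 3 and \eqref{boundary}. So $U=u$, and the whole sequence converges.

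\emph{Step 5: the radius.} Since $\Delta u>0$ almost everywhere in $Q$, the function $u$ vanishes on no open subset of $Q$. Hence $\liminf r_n/\sqrt n\ge r$. Conversely, fix $\epsilon>0$ and let $t=\lceil r\sqrt n\rceil$. For large $n$ we have $u_n\le\epsilon n$ on the column $x_1=t$. Put $b=\lceil\sqrt{2\epsilon n}\rceil$ and $m(x)=\max(t+b-x_1,0)$. Applying (L) to $v=m(m+1)/2$ on $\{x_1>t\}$ gives $r_n\le t+b$.
\end{proof}

\section{The Plane}\label{sec:plane}

We will build the graph of the complex gradient $p=u_{x_1}-iu_{x_2}$ of the required function $u$. This graph is a surface in $\C^2$ with one flat piece for each circle.

The \emph{slope} of a nonzero vector $\vv=(z,p)\in\C^2$ is $p/z$, and $\det(\vv,\vv')=zp'-z'p$. All spans are over $\R$. To a circle $C$ with center $w$ and radius $\rho$ we attach the plane
\[ \Pi_C=\{(z,\,wz+\rho\bar z):z\in\C\}. \]
Its translates are the graphs of the complex gradients of quadratics with Hessian $A_C$. The vectors of $\Pi_C$ with $\arg z=\theta$ have slope
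\begin{equation}\label{slope}
w+\rho e^{-2i\theta}\in C .
\end{equation}
If $C$ and $C'$ are tangent, then $A_C-A_{C'}$ has eigenvalues $2\rho$ and $-2\rho'$, so $\Pi_C\cap\Pi_{C'}=0$.

Matrices in $SL_2(\C)$ act on slopes by M\"obius maps. This lets us check statements about the planes $\Pi_C$ on one example.

\begin{lemma}\label{lem:mobius}
If $M\in SL_2(\C)$ maps the disk bounded by $C$ onto the disk bounded by $C'$, then $M\Pi_C=\Pi_{C'}$.
\end{lemma}

\begin{proof}
The slopes of $M\Pi_C$ fill out $C'$, so $M\Pi_C=\{(z,w'z+\beta\bar z)\}$ with $|\beta|=\rho'$. On this plane $\det(\vv,\vv')=-2i\beta\im(\bar zz')$, and $\im(\bar zz')<0$ exactly when the slope of $\vv+t\vv'$ moves counterclockwise as $t$ increases. The same holds on $\Pi_C$ with $\rho$ in place of $\beta$. Since $M$ preserves determinants and the sense of rotation, $\beta>0$.
\end{proof}

\subsection{Filling the Gaps}
We generate the circles in the following order. Generation $0$ consists of the large circles. The regions between them are \emph{quadrilateral gaps}, each cut in half by a vertical line of the packing. To pass to the next generation, inscribe a circle in each half of every quadrilateral gap. The two new circles touch on the line, and leave two quadrilateral gaps and two \emph{triangular gaps}. At the same time, inscribe a circle in every existing triangular gap, leaving three triangular gaps.

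\begin{definition}
A \emph{drawing} assigns a \emph{vertex} in $\C^2$ to each point of tangency, so that vertices belonging to the same circle $C$ differ by elements of $\Pi_C$.
\end{definition}

In a drawing, each gap becomes a closed polygon with one side for each circle bounding it. We now single out the drawings of a gap that can be refined forever.

Consider a triangular gap bounded by $C_1,C_2,C_3$ in clockwise order, with inscribed circle $C_0$. Indices $1,2,3$ are read modulo $3$. The \emph{frame} of the gap is the triple $\vv_1,\vv_2,\vv_3$, unique up to a common sign, such that $\vv_j$ has slope $C_{j+1}\cap C_{j+2}$, the sum $\vv_1+\vv_2+\vv_3$ is $0$, and $\det(\vv_1,\vv_2)=1$. Put $\gv_j=\vv_{j+1}+i\vv_{j+2}$, so that $\gv_1+\gv_2+\gv_3=0$. Then
\begin{equation}\label{triplanes}
\Pi_{C_j}=\spn(\vv_{j+1},i\vv_{j+2}),\qquad i\gv_j\in\Pi_{C_0}.
\end{equation}
Indeed, any two frames are related by an element of $SL_2(\C)$, which maps one gap onto the other, so by Lemma~\ref{lem:mobius} one example suffices. Take $C_1,C_2,C_3,C_0$ with centers $\frac12+i,\ \frac12,\ \frac18+\frac i2,\ \frac7{24}+\frac i2$ and radii $\frac12,\frac12,\frac18,\frac1{24}$. Then
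\[ \vv_1=(-2-i,\,-i),\qquad \vv_2=(1+2i,\,-1+i),\qquad \vv_3=(1-i,\,1), \]
and \eqref{triplanes} is checked by substitution. It follows from \eqref{triplanes} that $\gv_j$ has slope $C_j\cap C_0$.

Call a drawing of the gap \emph{admissible} if, for some $s\in\R$, its vertices $P_{12},P_{23},P_{31}$ satisfy $P_{j,j+1}-P_{j-1,j}=s\gv_j$ for all $j$. Its \emph{energy} is $\En=s^2\sum|\vv_j|^2$. If the condition holds for one $j$ then it holds for all, because the other two planes meet only in $0$.

The following lemma is the Apollonian triangulation of \cite{LPS16}, written in these coordinates.

\begin{lemma}\label{lem:tri}
An admissible drawing of a triangular gap extends to $C_0$ so that the three new gaps are admissible and have total energy at most $0.941\,\En$.
\end{lemma}

\begin{proof}
Let $P_{0j}=P_{j-1,j}+\frac s3(\gv_j+\vv_{j+1})$, so that $P_{j,j+1}-P_{0j}=\frac s3(\gv_j+i\vv_{j+2})$. The gap bounded by $C_1,C_2,C_0$ has frame $(-i\gv_2,\gv_1,\vv_3)$. Its sides are
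\[ \tfrac s3(\gv_1+i\vv_3),\qquad \tfrac s3(\vv_3+\gv_2),\qquad \tfrac s3\,i(\gv_1-\gv_2). \]
The last of these lies in $\Pi_{C_0}$, and the gap is admissible with parameter $s/3$. The other two gaps are symmetric.

The new energies add up to $\frac{s^2}9\big(\sum|\vv_j|^2+2\sum|\gv_j|^2\big)$. On triples with sum zero, the cyclic shift is unitary with eigenvalues $e^{\pm2\pi i/3}$. Since $|1+ie^{\pm2\pi i/3}|^2\le2+\sqrt3$, we get $\sum|\gv_j|^2\le(2+\sqrt3)\sum|\vv_j|^2$. Finally $(5+2\sqrt3)/9<0.941$.
\end{proof}

We turn to quadrilateral gaps, naming their corners and circles by compass directions. The gap of generation $0$ with south corner $\zeta\in\Z[i]$ is given the \emph{frame} $\ee=(1,\zeta)$, $\ff=(1,\zeta+i)$. When a gap with frame $(\ee,\ff)$ is refined, the lower and upper quadrilateral gaps are given the frames $(\ee,\ee+\ff)$ and $(\ee+\ff,\ff)$. All these frames have determinant $i$. The corners $S,E,N,W$ are the slopes of $\ee,\ \ee-i\ff,\ \ff,\ \ee+i\ff$, and the four planes are
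\begin{equation}\label{quadplanes}
\begin{aligned}
\Pi_{NW}&=\spn(\ff,\ \ee+i\ff), &\qquad \Pi_{NE}&=\spn(i\ff,\ \ff+i\ee),\\
\Pi_{SW}&=\spn(\ee,\ \ff-i\ee), & \Pi_{SE}&=\spn(i\ee,\ \ee-i\ff).
\end{aligned}
\end{equation}
One checks this for the gap at $\zeta=0$ and its two quadrilateral children, whose new circles have centers $\pm\frac18+\frac i2$ and radius $\frac18$. The general case follows by induction from Lemma~\ref{lem:mobius}.

Suppose the diagonal of a drawing is $P_N-P_S=\xi\ee+\eta\ff$, with $\xi,\eta\in\C$. By \eqref{quadplanes} the other two vertices are forced:
\begin{equation}\label{forced}
P_E-P_S=(\xi-i\re\eta)\ee-i(\re\xi)\ff,\qquad P_W-P_S=(\xi-\im\eta)\ee-(\im\xi)\ff .
\end{equation}
Let $\mu=0.583\ldots$ be the real root of
\begin{equation}\label{mu}
\mu(1+\mu)(1+2\mu)=2,
\end{equation}
and put $\nu=1+\mu+\mu^2$. Call the drawing \emph{admissible} if for some $a,b\in\R$
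\begin{equation}\label{rule}
P_N-P_S=(1-i)\,a\,(\ee+\mu\ff)+(1+i)\,b\,(\mu\ee+\ff).
\end{equation}
Its \emph{energy} is $\En=(a^2+b^2)(|\ee|^2+|\ff|^2)$.

\begin{lemma}\label{lem:quad}
An admissible drawing of a quadrilateral gap extends to the two new circles so that all four new gaps are admissible. The two quadrilateral gaps have total energy at most $0.92\,\En$, and the two triangular gaps have energy $O(\En)$, with an absolute constant.
\end{lemma}

\begin{proof}
Draw the lower and upper gaps admissibly, with parameters
\[ (a',b')=(a,\ \mu^2b)/\nu,\qquad (a'',b'')=(\mu^2a,\ b)/\nu . \]
Their diagonals add up to \eqref{rule}, so they fit end to end between $P_S$ and $P_N$. The result is a drawing, since each new vertex is joined to the others by sides lying in the correct planes. Their total energy is at most $3(1+\mu^4)\nu^{-2}\En<0.92\,\En$.

Let $P_E'$ be the east vertex of the lower gap. By \eqref{forced},
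\begin{align*}
P_E-P_S&=(a+\mu b)(\ee-i\ff)-\big((1+\mu)a+(1-\mu)b\big)\,i\ee,\\
P_E'-P_S&=(a'+\mu b')(\ee-i\ff)-\big((2+\mu)a'+b'\big)\,i\ee .
\end{align*}
Subtracting,
\[ \nu(P_E-P_E')=\mu(1+\mu)(a+b)(\ee-i\ff)-\big((\mu^3+2\mu^2+\mu-1)a+(1-\mu^2-\mu^3)b\big)\,i\ee . \]
Equation \eqref{mu} says precisely that each of the two cubic coefficients equals $\mu(1+\mu)/2$. Therefore
\[ P_E-P_E'=\frac{\mu(1+\mu)}{2\nu}\,(a+b)\,(2\ee-i\ee-2i\ff). \]
The eastern triangular gap is bounded by the $NE$ circle, the $SE$ circle and a new circle. In that order, its frame is
\[ \vv_1=-(1+i)\ee-\ff,\qquad \vv_2=i\ee+(1+i)\ff,\qquad \vv_3=\ee-i\ff, \]
so $\gv_2=2\ee-i\ee-2i\ff$. Hence this gap is admissible, with energy $O(\En)$.

The map $\xi\ee+\eta\ff\mapsto-i(\bar\xi\ee+\bar\eta\ff)$ reflects slopes in the vertical line, exchanges the eastern and western planes, and replaces $b$ by $-b$. So the side of the western triangular gap along the $SW$ circle also has as its slope the point where that circle touches the inscribed circle. That gap is therefore admissible too, with energy $O(\En)$.
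\end{proof}

By the two lemmas, the gaps of generation $N$ descending from an admissible gap of energy $\En$ have
\begin{equation}\label{decay}
\text{total energy }\ O(0.95^N\En).
\end{equation}

\subsection{The Initial Drawing}
Near the origin we need $p\approx-1/(2\pi z)$. The graph of this function has slope $\zeta=1/(2\pi z^2)$, which covers the $\zeta$-plane twice. So let $\Sigma$ be the double cover of the $\zeta$-plane branched at $0$. It consists of four half-planes
\[ \Sigma_j=\{j\pi\le\arg\zeta\le(j+1)\pi\},\qquad j\in\Z/4\Z . \]
From now on circles and gaps are lifted to $\Sigma$. Each gap lies in one half-plane. The branch point is a corner of four gaps, one in each $\Sigma_j$, and we allow it a separate vertex for each of them. Put
\[ \gamma=\frac2{1+\mu}=1.263\ldots,\qquad r=\tfrac12\sqrt{1+\gamma},\qquad Q=[-r,r]^2 . \]
Equation \eqref{mu} becomes $\gamma^3=(2-\gamma)(4-\gamma)$, which shows that $1+\gamma=\lambda$.

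\begin{lemma}\label{lem:initial}
There is a drawing $\zeta\mapsto(z(\zeta),p(\zeta))$ of generation $0$ on $\Sigma$ in which every gap is admissible, the vertex of the branch point in $\Sigma_j$ is $\big((-i)^j(1-i)r,\,0\big)$, and as $\zeta\to\infty$
\begin{equation}\label{asymp}
z(\zeta)=(1+o(1))(2\pi\zeta)^{-1/2},\qquad p(\zeta)=-(1+o(1))(\zeta/2\pi)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
In generation $0$, both $\ee$ and $\ff$ have first coordinate $1$. By \eqref{forced} and \eqref{rule}, four numbers $z_S,z_E,z_N,z_W$ are the first coordinates of an admissible drawing if and only if, with $\delta=z_N-z_S$,
\begin{equation}\label{system}
z_E-z_W=-i\delta,\qquad z_E+z_W-z_N-z_S=-i\gamma\bar\delta .
\end{equation}
We solve this system by integrating exponential solutions, in the manner of Kenyon \cite{Ken}. For $t=s+i\theta$ put
\[ \sigma=\gamma\cosh t,\quad \tau=i\gamma\sinh t,\quad X=\frac{\sigma+1}{\sigma-1},\quad Y=\frac{\tau+1}{\tau-1}. \]
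The points of tangency are $m+il$ and $m+il+\frac{1+i}2$ for $m,l\in\Z$. Let
\[ \Phi_{m+il}=\frac{\tau}{\sigma^2-1}X^mY^l,\qquad \Phi_{m+il+\frac{1+i}2}=\frac{-i\tau}{(\sigma-1)(\tau-1)}X^mY^l . \]
For $\zeta\in\Sigma_j$ define
\begin{equation}\label{integral}
z(\zeta)=\frac1\pi\sqrt{\frac\gamma2}\int_{-\infty}^\infty e^{-t/2}\,\Phi_\zeta(t)\,ds,\qquad t=s+i\Big(\frac\pi2-j\pi\Big).
\end{equation}
On this line $\sigma$ is imaginary and $|\tau|\ge\gamma>1$. So there are no poles on it, and $\Phi_\zeta=O(e^{-|s|})$.

\emph{Consistency.} Since $\gamma>1$, all poles of $\Phi_\zeta$ lie on the imaginary axis $t=i\theta$, where $\sigma=\gamma\cos\theta$ and $\tau=-\gamma\sin\theta$. There is a pole at $\sigma=\pm1$ only if $\pm\re\zeta\ge0$, and at $\tau=\pm1$ only if $\pm\im\zeta>0$. For a nonzero real $\zeta$ shared by two half-planes, no pole lies between the two lines of integration, so the two definitions agree.

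\emph{The system.} For the gap with south corner $m+il$, put $\Psi=2\tau X^mY^l/((\sigma^2-1)(\tau-1))$. Then
\[ \Phi_N-\Phi_S=\Psi,\quad \Phi_N+\Phi_S=\tau\Psi,\quad \Phi_E-\Phi_W=-i\Psi,\quad \Phi_E+\Phi_W=-i\sigma\Psi . \]
This gives the first equation of \eqref{system}. It also gives
\[ \Phi_E+\Phi_W-\Phi_N-\Phi_S=-i(\sigma-i\tau)\Psi=-i\gamma e^t\Psi . \]
The substitution $s\mapsto-s$ sends $t$ to $-\bar t$ and conjugates $\sigma$, $\tau$ and $\Psi$. So $\int e^{t/2}\Psi\,ds$ is the conjugate of $\int e^{-t/2}\Psi\,ds$, which gives the second equation.

\emph{The corners.} For $\zeta=0$, the integral in \eqref{integral} is $(-i)^je^{-i\pi/4}$ times
\[ \int_{-\infty}^\infty\frac{\gamma\cosh(s/2)\cosh s}{1+\gamma^2\sinh^2s}\,ds
=2\gamma\int_{-\infty}^\infty\frac{(1+2v^2)\,dv}{1+4\gamma^2v^2+4\gamma^2v^4}=\pi\sqrt{\frac{1+\gamma}\gamma}. \]
Here $v=\sinh(s/2)$, and we used $\int_{\R}\frac{(1+av^2)\,dv}{1+bv^2+cv^4}=\frac{\pi(1+a/\sqrt c)}{\sqrt{b+2\sqrt c}}$. Thus $z(0)=(-i)^j(1-i)r$.

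\emph{Asymptotics of $z$.} Move the line of integration to height $\theta$, a multiple of $\pi/2$ nearest to $\pi-\arg\zeta$. No pole is crossed. On the new line one of $\sigma,\tau$ is imaginary. The other is real, and its sign makes the corresponding factor of $X^mY^l$ decay. Hence, for some $c>0$,
\[ \Phi_\zeta=O\big(e^{-|s|}\exp(-c|\zeta|e^{-|s|})\big). \]
The range $s>0$ therefore contributes $O(|\zeta|^{-3/2})$. When $\zeta\to\infty$ with $|\zeta|e^s$ bounded,
\[ \Phi_\zeta=-(1+o(1))\,\frac{2i}\gamma\,e^t\exp(4\zeta e^t/\gamma). \]
Shifting $s$ by $\log|\zeta|$ and using dominated convergence, the integral in \eqref{integral} is asymptotic to
\[ -\frac{2i}\gamma\int_{-\infty}^\infty e^{t/2}\exp(4\zeta e^t/\gamma)\,ds=\sqrt{\pi/\gamma}\;\zeta^{-1/2}. \]
This proves the first half of \eqref{asymp}.

\emph{The second coordinate.} We need constants $\beta_C$ such that $p=w_Cz+\frac12\bar z+\beta_C$ at each vertex of each large circle $C$, where $w_C$ is its center. For circles tangent at $\zeta$ this requires
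\[ \beta_{C'}-\beta_C=-(w_{C'}-w_C)\,z(\zeta). \]
Around a gap these increments add up to $z_N-z_S-i(z_E-z_W)$, which is $0$ by \eqref{system}. The only other face of the tangency graph is the cycle of four circles through the branch point. Those with center $\frac12$ have $p=\re z+\beta_C$, and their two vertices at the branch point lie on a vertical side of $Q$. Those with center $-\frac12$ have $p=-i\im z+\beta_C$, and their two vertices lie on a horizontal side. So we may choose these four constants to make $p=0$ at the corners of $Q$. The constants $\beta_C$ therefore exist, and the gaps are admissible by \eqref{system}.

Summing the increments along a shortest path gives $\beta_C=-(2+o(1))(w_C/2\pi)^{1/2}$, and the second half of \eqref{asymp} follows.
\end{proof}

\subsection{The Limiting Odometer}
Refine the initial drawing indefinitely by Lemmas~\ref{lem:tri} and~\ref{lem:quad}. It remains to show that the resulting surface is a graph over $Q$. The key is that a patch can never cover a point with negative multiplicity.

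\begin{lemma}\label{lem:winding}
Suppose that the successive sides of a closed polygon in $\C$ are real multiples of $e^{i\theta_1},\ldots,e^{i\theta_m}$, where $\theta_1\ge\cdots\ge\theta_m\ge\theta_1-\pi$. Then its winding number is nonnegative around almost every point.
\end{lemma}

\begin{proof}
Take $z_0$ on none of the lines carrying the sides. Let $z$ travel around the polygon, pausing at each vertex while a variable $\theta$ decreases to the direction of the next side, so that $\theta$ ends at $\theta_1-\pi$. Let $\alpha$ be a continuous branch of $\arg(z-z_0)$. Along a side, $\alpha-\theta$ avoids $\pi\Z$, and at a vertex it does not decrease. So $\lfloor(\alpha-\theta)/\pi\rfloor$ never decreases. Its total change is $2\chi+1$, where $\chi$ is the winding number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
We construct a function $u$ satisfying the hypotheses of Proposition~\ref{prop:identify}, with $r=\frac12\sqrt\lambda$.

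\emph{Polygons.} Each side of a gap runs along a circle $C$ between two corners. Replace it by a path of two segments parallel to $\Pi_C$, whose slopes are those two corners, in order. By \eqref{triplanes} and \eqref{quadplanes}, each segment has length $O(\sqrt{\En})$, where $\En$ is the energy of the gap.

If $C$ is present in generation $N$, join these paths in counterclockwise order around $C$. For the four circles through the branch point, add the corresponding side of $Q\times\{0\}$, whose slope is $0$. We obtain a closed polygon $L_{C,N}$ in the graph of an affine function
\[ p_C(z)=wz+\rho\bar z+\beta_C \]
that does not depend on $N$. Let $\chi_{C,N}$ be the winding number function of its projection to the $z$-plane, and put $\chi_{C,N}=0$ if $C$ is not yet present. The slopes of the segments go once counterclockwise around $C$. So \eqref{slope} and Lemma~\ref{lem:winding} give $\chi_{C,N}\ge0$ almost everywhere.

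\emph{Local finiteness.} The gap of generation $0$ at $\zeta$ has $|a|+|b|=o(|\zeta|^{-1/2})$, by \eqref{asymp}. The refinement commutes with translations and with the shear $(z,p)\mapsto(z,p+\zeta z)$. So by \eqref{decay}, all paths descending from this gap stay within $o(|\zeta|^{-1/2})$ of its vertices in the coordinate $z$, and within $o(|\zeta|^{1/2})$ in the coordinate $p$. Thus \eqref{asymp} holds throughout the convex hulls of the polygons of circles near $\zeta$. In particular, only finitely many large circles and initial gaps contribute over a compact set $K\subset\C\setminus\{0\}$.

Refining a gap alters boundedly many of the $L_{C,N}$, each by a closed polygon with boundedly many sides of length $O(\sqrt\En)$. By \eqref{decay},
\[ \sum_C\|\chi_{C,N+1}-\chi_{C,N}\|_{L^1(K)}=O(0.95^N). \]
So the $\chi_{C,N}$ converge, in this summed sense, to nonnegative integer-valued functions $\chi_C$.

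\emph{The patches tile the square.} Traverse all circles and all gaps of generation $N$ counterclockwise. Every path is then used once in each direction, and only the sides of $Q\times\{0\}$ remain. They are traversed counterclockwise; for instance, the circle with center $\frac12$ and argument $0$ contributes the side from $(1-i)r$ to $(1+i)r$.

Let $\omega$ be a smooth $1$-form on $\C^2$ that vanishes for $z\notin K$. By Stokes' theorem its integral around a gap is $O(\En)$. Hence \eqref{decay} gives
\[ \sum_C\int_{L_{C,N}}\omega\ \longrightarrow\ \int_{\partial Q\times\{0\}}\omega . \]
Take $\omega=\phi(z)\,dx_l$ and $\omega=\phi(z)\,p\,dx_l$, with $\phi\in C_c^\infty(\C\setminus\{0\})$ and $l=1,2$. Green's formula yields, for $j=1,2$,
\begin{equation}\label{green}
\sum_C\int\chi_C\,\partial_j\phi=\int_Q\partial_j\phi,\qquad \sum_C\int\chi_C\,\partial_j(\phi\,p_C)=0 .
\end{equation}
By the first identity, $\sum\chi_C-1_Q$ is constant, and it vanishes for large $|z|$. Since the $\chi_C$ are nonnegative integers, they are the indicators of sets $\Omega_C$ that partition $Q$ up to a null set.

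Define $p=p_C$ on $\Omega_C$ and $p=0$ outside $Q$. By the second identity in \eqref{green}, the distributional derivatives of $p$ on $\C\setminus\{0\}$ are the locally bounded functions $\sum\chi_C\,\partial_jp_C$. So $\bar p$ is a locally Lipschitz vector field whose derivative on $\Omega_C$ is the symmetric matrix $A_C$. It vanishes outside $Q$, so it has no circulation around $0$. It is therefore the gradient of a function $u$ on $\C\setminus\{0\}$ that vanishes outside $Q$ and has $D^2u=A_C$ almost everywhere on $\Omega_C$.

\emph{The source.} On $Q\setminus\{0\}$ we have $0<\Delta u\le1$ almost everywhere. On the patches of circles in a bounded part of $\Sigma$, the function $p$ is bounded. On the patches of distant circles, $zp\to-1/2\pi$ by \eqref{asymp}. Thus $|\nabla u|=O(1/|z|)$. Subtracting the Newtonian potential of $\Delta u$ leaves a harmonic function with at most a logarithmic singularity at $0$. So for some real $m$,
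\[ u+\frac m{2\pi}\log|z|\in W^{2,q}_{\rm loc}(\C)\quad\text{for all }q<\infty . \]
Since $u$ has compact support, $m=\int_{Q\setminus\{0\}}\Delta u>0$. Hence $p=-m/(2\pi z)+O(1)$ tends to infinity as $z\to0$. Points near $0$ must then lie in patches of distant circles, and so $m=1$. Proposition~\ref{prop:identify} now applies.
\end{proof}

The trace of $A_C$ is the diameter of $C$. So Proposition~\ref{prop:identify} also gives the description of the limiting pattern stated after Theorem~\ref{thm:plane}.

\section{Higher Dimensions}\label{sec:high}

\subsection{Outer Bound}
The proof of \eqref{flp} in \cite{FLP} topples according to a function of one coordinate, clearing a slab in which the $n$ particles can spread. We instead clear a cylinder, using a sandpile in an intermediate dimension $j$. Raising the capacity to $K$ then costs a factor of about $K^{1/j}$ in the radius, rather than $K$. When the capacity and the dimension are raised geometrically, these costs have a bounded product.

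For $i\le d$ let
\[ c_i(d,k)=\limsup_{n\to\infty}\ (n/\omega_d)^{-1/d}\max\big\{(x_1^2+\cdots+x_i^2)^{1/2}\,:\,u_n^{d,k}(x)>0\big\}. \]
By Theorems~\ref{thm:LP} and~\ref{thm:plane},
\begin{equation}\label{base}
c_i(d,k)\le(k-d+1)^{-1/d}\quad(k\ge d),\qquad c_1(2,1)=\tfrac12\sqrt{\pi\lambda}<1.34 .
\end{equation}

\begin{lemma}\label{lem:raise}
For $i\le j\le d$ with $j\ge2$, and $K\ge k$,
\[ c_i(d,k)\le c_i(j,k)\,(K+2j-1)^{1/j}\,c_j(d,K). \]
\end{lemma}

\begin{proof}
Fix $\epsilon>0$, and put
\[ L=K+2j-1,\qquad \rho=(c_j(d,K)+\epsilon)(n/\omega_d)^{1/d},\qquad m=\lceil(1+\epsilon)L\omega_j\rho^j\rceil . \]
Let $B\subset\Z^j$ be the centered ball of radius $\rho+1$. For large $n$, the function $u_m^{j,L}$ is positive on $B$ by Theorem~\ref{thm:LP}. Also $u_n^{d,K}$ vanishes at every site outside $B\times\Z^{d-j}$ and at the neighbors of such a site.

The background of capacity $L$ on $\Z^j$ has height $-K$. A site that topples ends with nonnegative height, and a site that does not topple loses nothing. So $\Delta u_m^{j,L}+m\delta_o$ is nonnegative everywhere and at least $K$ on $B$. By least action $g=u_m^{j,k}-u_m^{j,L}$ is nonnegative, and
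\[ \Delta g\le k\ \text{ on }\Z^j,\qquad \Delta g\le k-K\ \text{ on }B . \]
Hence $v(x)=g(x_1,\ldots,x_j)+u_n^{d,K}(x)$ satisfies $\Delta v+n\delta_o\le k$ on $\Z^d$, and $u_n^{d,k}\le v$. Both terms of $v$ vanish wherever $u_m^{j,k}(x_1,\ldots,x_j)=0$. Let $n\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{lemma}\label{lem:chain}
If $k\ge2$ and $i\le\min(d,\lceil2k/3\rceil)$, then $c_i(d,k)\le2^{8/k}(2d)^{-1/d}$.
\end{lemma}

\begin{proof}
If $k>3d/2$, then by \eqref{base} it suffices to check that $2d/(k-d+1)\le2^{8d/k}$. The left side is below $1$ when $k\ge3d$. Otherwise it is below $4$, and the right side exceeds $2^{8/3}$.

For $k\le3d/2$ we use downward induction. Apply Lemma~\ref{lem:raise} with $j=\lceil2k/3\rceil\le\min(d,k)$ and $K=4k$. Since $K+2j-1\le(16k+1)/3$ and $k-j+1\ge(k+1)/3$,
\[ c_i(d,k)\le\Big(\frac{K+2j-1}{k-j+1}\Big)^{1/j}c_j(d,4k)\le16^{3/(2k)}\,2^{2/k}\,(2d)^{-1/d}=2^{8/k}(2d)^{-1/d}. \qedhere \]
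\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}, outer bound]
Since $d+k\le2d$, it suffices to show that $c_1(d,k)\le(1+12/k)(2d)^{-1/d}$. For $k\ge4$, convexity gives $2^{8/k}\le1+12/k$, and Lemma~\ref{lem:chain} applies.

For $k\le3$, use Lemma~\ref{lem:raise} with $j=2$ and $K=8$, followed by Lemma~\ref{lem:chain}:
\[ c_1(d,k)\le2\sqrt{11}\;c_1(2,k)\,(2d)^{-1/d}. \]
By \eqref{base}, the factor $2\sqrt{11}\,c_1(2,k)$ is less than $9$, $7$ and $5$ for $k=1$, $2$ and $3$ respectively.
\end{proof}

\subsection{Inner Bound}
Here we add a paraboloid to the odometer and estimate the minimum of the sum in two ways. Integrality enters through the fact that a positive second difference is at least $1$.

\begin{proof}[Proof of Theorem~\ref{thm:high}, inner bound]
Let
\[ q(x)=\tfrac12\sum_i x_i(x_i+1),\qquad W=u_n^{d,k}+q . \]
Then $W$ is integer-valued and $\Delta W+n\delta_o\le d+k$. Let $x^*$ minimize $W$. By least action $W-W(x^*)\ge u_n^{d,d+k}$, so $u_n^{d,d+k}(x^*)=0$. Theorem~\ref{thm:LP} gives $|x^*|\ge R_n-O(1)$, and hence
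\begin{equation}\label{minlow}
\min W\ge q(x^*)\ge\big(\tfrac12-o(1)\big)R_n^2 .
\end{equation}

Let $\widehat W$ be the largest convex function on $\R^d$ that lies below $W$ on $\Z^d$, and write $\Delta_i$ for the second difference in direction $e_i$. Since $W$ grows superlinearly, each point of the graph of $\widehat W$ is a convex combination of extreme points $(y,W(y))$ with $y\in\Z^d$. At such a point every $\Delta_iW(y)$ is a positive integer, and their sum is at most $d+k$. So $\Delta_1W(y)\le k+1$. Shifting the convex combination by $\pm e_1$ shows that $\Delta_1\widehat W\le k+1$ everywhere.

Now $q\le\widehat W\le W$ on $\Z^d$. So $\widehat W(te_1)-q(te_1)$ vanishes for integers $t>r_n$, and its second differences are at most $k$. For integers $t\le r_n$ it is therefore at most $\frac k2(r_n+1-t)(r_n+2-t)$. Taking $t=\lfloor kr_n/(k+1)\rfloor$ gives
\[ \min W=\min\widehat W\le\frac{k}{2(k+1)}\,r_n^2+O(r_n). \]
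Comparing with \eqref{minlow} completes the proof.
\end{proof}

\section{Large Dimension}

Lemma~\ref{lem:raise} also shows that the growth constants settle down as the dimension increases. Taking $K=2j$ and using Lemma~\ref{lem:chain}, for $d\ge j\ge\max(2,k)$ we have
\[ c_1(d,k)\le(4j-1)^{1/j}\,2^{4/j}\,c_1(j,k). \]
Let $d\to\infty$, and then let $j\to\infty$ along a sequence attaining the lower limit of $c_1(j,k)$. Together with Theorem~\ref{thm:high}, this proves the following.

\begin{prop}
For each $k\ge1$ the limit $\lim_{d\to\infty}c_1(d,k)$ exists, and it lies between $\sqrt{1+1/k}$ and $1+12/k$.
\end{prop}

We do not know this limit for any $k$, nor the exact value of $c_1(d,k)$ for any $d\ge3$. The proof of Theorem~\ref{thm:plane} depends on the description of $\Gamma$ in Theorem~\ref{thm:LPS}, and we know of no such description in three dimensions.

\end{document}
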